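\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem*{The*}{Compactness Theorem}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\side}{side}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Optimal Realizations of Riemann Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Every compact Riemann surface admits conformal embeddings into $\R^3$. We
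  prove that the infimum of the Willmore energy over these embeddings is always
  attained by a conformal immersion of class $C^2$ that has no branch points
  and does not cross itself. There is no assumption on the genus, the
  conformal type or the energy. The minimizer solves the Euler--Lagrange
  equation of constrained Willmore surfaces with a pressure term at the points
  where it touches itself, and it is smooth at all other points. We also show
  that for some tori such self--contact cannot be avoided.
\end{abstract}

\maketitle

\section{Introduction}

In 1961 A.~Garsia \cite{Ga} settled a problem of F.~Klein by showing that each
compact Riemann surface $M$ is conformally equivalent to an embedded surface in
$\R^3$. His construction does not single out a particular shape. Bohle, Peters
and Pinkall \cite{BPP} asked for the best one, with quality measured by the
Willmore energy $\W=\int H^2d\sigma$. They showed that critical points under
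the conformal constraint satisfy
\begin{equation}\label{eq:cw}
  (\Delta H+2H(H^2-G))\,d\sigma=\delta^*(q)
\end{equation}
for a holomorphic quadratic differential $q$, where $G$ is the Gaussian
curvature and $\delta^*(q)=4\ip{\Re q,\mathring A}d\sigma$.

Whether a best shape exists has been known only at low energy. Kuwert and
Sch\"atzle \cite{KS} found a smooth embedded minimizer whenever $M$ has a
conformal immersion with $\W<8\pi$. For tori see also \cite{HN,HP}. For general
$M$, Kuwert and Li \cite{KL} and Rivi\`ere \cite{Ri} obtained minimizers among
\emph{branched} conformal immersions of class $W^{2,2}$. These need not resemble
an embedding. For the Bolza surface, for example, the doubly covered round
sphere is such a minimizer, by \cite{LY,NS}.

In this paper we solve the existence and regularity problem for embeddings
without any restriction on $M$. Our main result, Theorem~\ref{th:main}, states
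that every minimizing sequence of conformal embeddings subconverges, up to
M\"obius transformations, to an unbranched conformal immersion of class $C^2$
that attains the infimum. Its sheets may touch, but they do not cross. It
satisfies \eqref{eq:cw} up to the pressure that touching sheets exert on each
other. By Theorem~\ref{th:contact} one cannot ask for a smooth embedded
minimizer in general.

In Section~\ref{sec:limits} we show that limits of embeddings have no branch
points and that their sheets are ordered. We also describe a surgery that
replaces all sheets in a small ball at once and keeps them disjoint. It is a
version of L.~Simon's biharmonic comparison \cite{Si}.

In Section~\ref{sec:constraint} we replace the conformal constraint by a penalty
term. As in \cite{KS,Sch}, the conformal type is controlled through its second
variation. The new difficulty is that sheets in contact have to move together,
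so their effects on the conformal type might cancel. We show that complete
cancellation would produce a one--sided closed surface in $\R^3$.

Section~\ref{sec:main} contains the proof of the main result. Its last steps
adapt arguments of Frehse \cite{Fr} and Caffarelli and Friedman \cite{CF} from a
linear plate over a fixed obstacle to an arbitrary number of curved sheets.

In Section~\ref{sec:contact} we prove that the optimal realizations of certain
long tori touch themselves. The appendix supplies the extension lemma needed for
the surgery.

\section{Limits of Conformal Embeddings}\label{sec:limits}

In this section we describe the limits of embeddings whose energies are bounded
and whose conformal types converge.

Let $M$ be a compact Riemann surface of genus at least one (in genus zero the
round sphere is optimal). We write $\nu$ and $A$ for the unit normal and the
second fundamental form of an immersion, and we put
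$\X=C^1\cap W^{2,2}(M,\R^3)$. The Gauss--Bonnet theorem and the monotonicity
formula \cite{Si} give
\begin{equation}\label{eq:basic}
  4\W(f)=\int_M|A|^2d\sigma+4\pi\chi(M),\qquad
  \int_{f^{-1}(B_r(y))}d\sigma\le C\,\W(f)\,r^2 .
\end{equation}

We regard Teichm\"uller space as a bounded domain in $\C^{d/2}=\R^d$, by the Bers
embedding or, for tori, as the unit disc. Let $\tau_0$ be the point given by
$M$. A Beltrami coefficient $\beta$ in the unit ball of $L^\infty$ determines a
point $\tau(\beta)$, which depends holomorphically on $\beta$. We use three
standard facts, see \cite{Gar}.
\begin{itemize}
\item[(T1)] For each $e\in\R^d$ there is a holomorphic quadratic differential
  $q$, non--zero if $e\ne0$, such that a variation $\dot g$ of a conformal metric
  on $M$ changes $\ip{e,\tau}$ by $\int\ip{\Re q,\dot g}d\sigma$.
\item[(T2)] If $\beta_k\to\beta$ almost everywhere and
  $\|\beta_k\|_\infty\le c<1$, then $\tau(\beta_k)\to\tau(\beta)$.
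\item[(T3)] The Reich--Strebel inequality gives
  $|\tau(\beta)-\tau_0|\le C\|\beta\|_1$ for $\|\beta\|_\infty\le\frac12$. By
  Cauchy's estimate, $|D^2\tau(0)(\beta,\beta)|\le C\|\beta\|_1\|\beta\|_\infty$.
\end{itemize}
We write $\tau(f)$ for the class of the metric induced by $f$ and put
\[ w(\tau)=\inf\{\W(f)\mid f\colon M\to\R^3\text{ a smooth embedding},\
  \tau(f)=\tau\}. \]
This is finite by \cite{Ga}.

A \emph{$W^{2,2}$--conformal immersion} is a map of class $W^{2,2}$ whose induced
metric has the local form $e^{2u}|dz|^2$ with bounded $u$. By \cite{MS,He},
$u$ is continuous, and on a disc where $\int|A|^2d\sigma$ is small
\begin{equation}\label{eq:helein}
  u=v+\text{harmonic},\qquad \|v\|_\infty+\|\nabla v\|_2\le C\int|A|^2d\sigma .
\end{equation}
The Poincar\'e inequality shows that such an immersion of $M$ is uniformly flat
at small scales:
\begin{itemize}
\item[(F)] For each $\eps>0$ there is $\rho>0$ with the following property. Let
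  $z$ be a coordinate from a fixed finite atlas, centered at $x$ and scaled so
  that $u(x)=0$. For every $r\le100\rho$ there is a linear isometry
  $L\colon\C\to\R^3$ with $|f(z)-f(x)-Lz|\le\eps r$ for $|z|\le r$.
\end{itemize}
From now on $\rho$ belongs to $\eps=10^{-3}$. In particular, $f$ almost preserves
intrinsic distances up to $10\rho$. The following is proved in
\cite[Sections~3 and~4]{KL} and in \cite{Ri}.

\begin{The*}
  Let $f_k$ be smooth immersions with bounded Willmore energy and
  $\tau(f_k)\to\tau_0$. After passing to a subsequence, reparametrizing and
  applying M\"obius transformations, the induced complex structures converge
  smoothly to that of $M$, and there is a finite set $S$ such that locally on
  $M\setminus S$ the $u_k$ are bounded and $f_k\to f$ weakly in $W^{2,2}$. The
  limit is continuous on $M$ and $\int|A|^2d\sigma<\infty$. Near each point of
  $S$ one has $u-(m-1)\log|z|\in C^0\cap W^{1,2}$ for an integer $m\ge1$.
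\end{The*}

We call such a sequence \emph{normalized} if in addition $df_k\to df$ almost
everywhere and $|A_k|^2d\sigma_k$ converges to a measure $\mu$ on $M$. Holomorphic
coordinates for $f_k$ are chosen to converge smoothly to those of $M$ and are
denoted by the same letter.

\begin{Lem}\label{lem:flat}
  Given planar domains $\Omega'\Subset\Omega$, an area bound and $\eps>0$, there
  is $\eta>0$ such that the following holds. If a conformal immersion $g$ of
  $\Omega$ obeys the area bound, $\int|A|^2d\sigma\le\eta$ and
  $|g-(z,0)|\le\eta$, then $|u|\le\eps$ on $\Omega'$ and
  $\|g-(z,0)\|_{W^{2,2}(\Omega')}\le\eps$.
\end{Lem}
\begin{proof}
  Take a sequence with $\eta\to0$ and apply \eqref{eq:helein} on discs. The
  harmonic parts are locally bounded above by the area bound. They do not tend
  to $-\infty$, since the limit is not constant. So they subconverge smoothly.
  Because $|D^2g|\le Ce^u(|\nabla u|+e^u|A|)$, the maps are locally bounded in
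  $W^{2,2}$ and converge in $W^{1,2}$. Hence the harmonic parts tend to zero,
  and the claim follows from the same inequality.
\end{proof}

Until Corollary~\ref{cor:limit}, $f_k$ is a normalized sequence of
\emph{embeddings}.

\begin{Lem}\label{lem:branch}
  The limit $f$ is a $W^{2,2}$--conformal immersion of $M$.
\end{Lem}
\begin{proof}
  We have to show $m=1$ at each point of $S$. Rescalings of $f$ at this point
  subconverge, locally uniformly on $\C\setminus\{0\}$, to a conformal immersion
  with $A=0$ and conformal factor $m|z|^{m-1}$. Up to a motion this is
  $(z^m,0)$. So on a suitable annulus a rescaling of $f_k$ is uniformly close to
  $(z^m,0)$. The preimage of a generic vertical circular cylinder separates the
  boundary circles of the annulus and thus contains an essential simple closed
  curve. Its image is a simple closed curve that winds $m$ times around the
  cylinder. Therefore $m=1$.
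\end{proof}

For $y\in f(M)$ put $\mu_y(r)=\mu(f^{-1}(B_r(y)))$. By (F), the set
$f^{-1}(\bar B_\rho(y))$ splits into clusters of diameter less than $3\rho$ and
mutual distance at least $10\rho$. Their number is bounded independently of $y$.
In each cluster choose a point $x_i$ that minimizes $d_i=|f(x_i)-y|$. Given
$\eta,r_0>0$, we call a radius $r\le r_0$ \emph{good} for $y$ if
\[ d_i\notin[\eta r,16r]\ \text{ for all } i\qquad\text{and}\qquad
   \mu_y(16r)-\mu_y(r/16)\le\eta . \]
For fixed $y$ all sufficiently small radii are good.

\begin{Pro}\label{pro:surgery}
  There are $\eta,r_0,C>0$ with the following property. Let $Y=f(S)$ if
  $S\neq\emptyset$, and otherwise let $Y$ consist of an arbitrary point of
  $f(M)$. If $r$ is good for all $y\in Y$, there are smooth embeddings
  $\tilde f_k$ such that, up to errors that vanish as $k\to\infty$,
  \begin{gather*}
    \|\tilde f_k-f\|_\infty\le Cr,\qquad|\tau(\tilde f_k)-\tau_0|\le C\sqrt r,\\
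    4\W(\tilde f_k)\le4\W(f_k)+\sum_{y\in Y}
    \Big(C\big(\mu_y(16r)-\mu_y(r/16)\big)-\mu_y(r/16)\Big).
  \end{gather*}
\end{Pro}
\begin{proof}
  We may assume that $\rho$ is small compared to the distances between the
  points of $f(S)$, so that these points can be treated separately. Consider
  the $x_i$ with $d_i<\eta r$, with coordinates as in (F). The discs $|z|<4r$
  cover $f^{-1}(B_{3r}(y))$. The annuli $r/8\le|z|\le8r$ avoid $S$ and are mapped
  into $B_{16r}(y)\setminus B_{r/16}(y)$.

  Rescale so that $y=0$ and $r=1$. For small $r_0$ and large $k$, the map $f_k$ is
  $C\eta$--close to a linear isometry on each annulus. The images of the annuli
  are disjoint and transversal intersections are stable. So the angles between
  the corresponding planes tend to zero with $\eta$. After a rotation of $\R^3$
  and rotations or reflections of the coordinates, Lemma~\ref{lem:flat} and
  \eqref{eq:basic} show that Lemma~\ref{lem:extension} of the appendix applies.

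  We remove from $M$ the discs bounded by the curves of that lemma and insert
  its graphs. The removed discs contain $S$ and $f^{-1}(B_{r/16}(y))$. On the
  rest of $M$ the convergence is uniform, so the rest does not meet the interior
  of the graphs. We obtain an embedded, piecewise smooth $C^1$--surface, which we
  approximate in $\X$ by smooth embeddings $\tilde f_k$. The first inequality is
  clear, and the third follows from \eqref{eq:basic}.

  For the second, return to the original scale. Take the disc $|z|<\rho$ around
  $x_i$ after the surgery and map it conformally onto $|z|<\rho$ by a function
  $\phi$ whose zero lies in the new part. On $3r\le|z|\le\rho$ the function
  $\log|\phi/z|$ is harmonic, is at most $\log(\rho/3r)$ and vanishes for
  $|z|=\rho$. Its circular means vanish, because $\phi/z$ has winding number
  zero. So its Fourier coefficients on $|z|=3r$ are $O(|\log r|)$, and on
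  $\rho/2\le|z|\le\rho$ the map $\phi$ is $O(r|\log r|)$--close in $C^1$ to a
  rotation. Interpolation gives a homeomorphism between the new and the old
  surface which is the identity outside these discs and has Beltrami
  coefficient $O(\sqrt r)$.
\end{proof}

\begin{Def}
  A \emph{weak embedding} of $M$ is a $W^{2,2}$--conformal immersion that is a
  uniform limit of smooth embeddings.
\end{Def}

Letting $r\to0$ in Proposition~\ref{pro:surgery} we obtain the following.

\begin{Cor}\label{cor:limit}
  The limit of a normalized sequence of embeddings is a weak embedding.
\end{Cor}

Now let $f$ be any weak embedding. Its normal need not be continuous, but the
surface still has two sides. Let $D_x$ be the intrinsic ball of radius $\rho$
around $x$. For $r\le\rho$ let $n$ be the oriented unit normal of the isometry
$L$ in (F). We call $f(x)+\frac r4n$ a \emph{test point} of $x$. A point of
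$B_{\rho/2}(f(x))\setminus f(D_x)$ lies on the \emph{positive side} of $x$ if
paths in this ball that join it to a test point have even intersection number
with $f|_{D_x}$. Otherwise it lies on the \emph{negative side}. By (F) this does
not depend on $r$ or $L$, and it is unchanged if $x$ is moved slightly.

The preimage of a small ball around $y\in f(M)$ is a disjoint union of
neighborhoods $U_1,\dots,U_N$ of the points of $f^{-1}(y)$. We call them the
\emph{sheets} at $y$. The set
$\mathcal P=\{(x',x)\mid x'\ne x,\ f(x')=f(x)\}$ of \emph{contact pairs} is
compact.

\begin{Lem}\label{lem:order}
  There is a locally constant function $\side\colon\mathcal P\to\{\pm1\}$ with
  the following property. At each $y\in f(M)$ one can number the sheets, and call
  one side of each the upper side, so that $f(U_i)\setminus f(U_j)$ lies on the
  upper side of $U_j$ for $i>j$ and on the lower side for $i<j$. On
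  $\mathcal P\cap(U_i\times U_j)$, the function $\side$ is the sign of this side.
\end{Lem}
\begin{proof}
  Let $f_k\to f$ uniformly, with $f_k$ embedded. For large $k$ the sides are also
  defined for $f_k$, using the same balls and the test points at scale $\rho$.
  Consider the open set of pairs $(x',x)$ of intrinsic distance greater than
  $2\rho$ with $|f(x')-f(x)|<\rho/10$. On it, the side of $f_k|_{D_x}$ on which
  $f_k(x')$ lies is a locally constant function. A subsequence of these functions
  converges on each component, and we call the limit $\side$. If
  $f(x')\notin f(D_x)$, then $\side(x',x)$ is the side on which $f(x')$ lies.

  In particular no sheet at $y$ has points on both sides of another one. By (F),
  at a small scale all of them are therefore close to one plane, which we call
  horizontal. This defines the upper sides. Say that $i$ is above $j$ if $\side$
  indicates the upper side of $U_j$ on $U_i\times U_j$. For large $k$, a generic
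  vertical segment near $y$ meets each $f_k(U_i)$ in an odd number of points, the
  $i$--points. If $i$ is above $j$, every $i$--point has an even number of
  $j$--points over it. Otherwise every $i$--point has an odd number over it.

  Suppose that the highest of all $i$-- and $j$--points is an $i$--point. Then
  $i$ is above $j$. The lowest of these points is then a $j$--point, so $j$ is not
  above $i$. Hence the relation is the total order given by the highest points.
\end{proof}

\begin{Lem}\label{lem:free}
  Neither of the closed sets
  $M^\pm=\{x\mid\side(x',x)=\pm1\text{ for some }(x',x)\in\mathcal P\}$ is all of
  $M$.
\end{Lem}
\begin{proof}
  Suppose $M^-=M$. The other case follows by reversing the orientation. Let
  $\iota(x)$ be the neighbor of $x$ on its negative side in the ordered set
  $f^{-1}(f(x))$. By Lemma~\ref{lem:order}, if two sheets pass through a point,
  then so do all sheets between them. Hence near $x$ the image of the sheet of $x$
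  is contained in that of $\iota(x)$, and $\iota$ is a local homeomorphism.
  So $\side(x,\iota(x))$ is constant. If it were $+1$, the points
  $x,\iota(x),\iota^2(x),\dots$ would form a strictly monotone sequence in a
  finite set. Thus it is $-1$, and $\iota$ is an involution without fixed points.
  The sheets come in coinciding pairs whose positive sides face away from each
  other, and $f$ factors through the closed surface $M/\iota$.

  For $p\notin f(M)$ let $\deg p\in\Z_2$ be the intersection number of $M/\iota$
  with a path from $p$ to infinity. Let $n(x)$ be the number of pairs through
  $f(x)$ on the positive side of $x$, and put $c(x)=\deg p+n(x)\in\Z_2$, where $p$
  is a test point of $x$ at a sufficiently small scale. If $x$ is moved slightly,
  the new test point is separated from the old one by exactly those of the $n(x)$
  pairs that no longer pass through $f(x)$. So $c$ is locally constant. But the
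  test points of $x$ and $\iota(x)$ are separated by all $n(x)+n(\iota(x))+1$
  pairs. This gives $c(\iota(x))=c(x)+1$, which is impossible on the connected
  surface $M$.
\end{proof}

\section{The Conformal Constraint}\label{sec:constraint}

In this section we show that a change of the conformal type can lower the energy
of an embedding at most linearly. We only use diffeomorphisms of $\R^3$, since
these preserve embeddedness however close the sheets are.

Let $f$ be a weak embedding and $q=\varphi\,dz^2$ a bounded measurable quadratic
differential. We regard $\Re q$ as a field $Q$ of symmetric $3\times3$--matrices
that are trace free and annihilate $\nu$. For vector fields $Z$ on $\R^3$ and
$V=Z\circ f$ one has
\begin{equation}\label{eq:stress}
  \ip{Q,DZ\circ f}\,d\sigma
  =4\Re\big(\varphi\,e^{-2u}\ip{f_{\bar z},V_{\bar z}}\big)\,dx\,dy .
\end{equation}
At almost every point of $f(M)$ all sheets have the same tangent plane, as is
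always the case for rectifiable sets.

\begin{Pro}\label{pro:cancel}
  If $q$ is holomorphic and $T(y)=\sum_{f(x)=y}Q(x)$ vanishes almost everywhere
  on $f(M)$, then $q=0$.
\end{Pro}
\begin{proof}
  Let $Q^\pm(x)$ be the sum of the $Q(x')$ over the contact pairs with
  $\side(x',x)=\pm1$. These fields belong to bounded measurable quadratic
  differentials $q^\pm=\varphi^\pm dz^2$ on $M$, and $q+q^++q^-=0$. We show that
  $q^+$ is holomorphic. The same then holds for $q^-$. Since $q^\pm$ vanishes on
  the non--empty open set $M\setminus M^\pm$, this proves the claim.

  The derivative $(e^{-2u}f_{\bar z})_{\bar z}$ is normal and square integrable.
  By \eqref{eq:stress}, the divergence of the matrix valued measure
  $f_*(Q\,d\sigma|_{U_i})$ is therefore a normal $L^2$--field on $f(U_i)$. Fix a
  sheet $U_j$ and let $T^+$ be the sum of these measures over all sheets on its
  positive side. At a point outside $f(U_j)$, either all sheets through that
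  point occur in the sum or none does. Since $T=0$, the measure $T^+$ is
  supported in $f(U_j)$ and equals $f_*(Q^+d\sigma|_{U_j})$. Its divergence is
  also supported there and is thus a normal $L^2$--field on $f(U_j)$. So for some
  $a\in L^2$
  \[ \Re\int_{U_j}\varphi^+e^{-2u}\ip{f_{\bar z},V_{\bar z}}\,dx\,dy
     =\int_{U_j}a\,\ip{\nu,V}\,dx\,dy \]
  for all compactly supported $V=Z\circ f$. Because $f|_{U_j}$ is bi--Lipschitz,
  this extends by approximation to Lipschitz maps $V$ and then to
  $V\in W^{1,2}$. For $V=vf_z+\bar vf_{\bar z}$ with $v\in C_0^\infty$ it reads
  $\Re\int\varphi^+v_{\bar z}=0$. By Weyl's lemma $\varphi^+$ is holomorphic.
\end{proof}

For small $Z\in C_0^\infty(\R^3,\R^3)$ put $F(Z)=\tau(f+Z\circ f)$.

\begin{Lem}\label{lem:negative}
  There is a finite dimensional space $\mathcal Z\subset C_0^\infty(\R^3,\R^3)$
  such that, for every unit vector $e\in\R^d$, the form $\ip{e,D^2F(0)}$ is
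  negative definite on some subspace of $\mathcal Z$ of dimension $d+1$.
\end{Lem}
\begin{proof}
  The condition is open in $e$ and the unit sphere is compact. So it suffices to
  treat one $e$. Let $q$ be given by (T1). By Proposition~\ref{pro:cancel} there
  is a point $y$ with $T(y)\ne0$ whose preimages are Lebesgue points of $df$ with
  a common tangent plane $n^\perp$. For $h\in C_0^\infty(\R^3)$ put
  $Z_r(p)=r\,h((p-y)/r)\,n$. The metric of $f+tZ_r\circ f$ is $g+tg_1+t^2g_2$,
  where, with $h_r=r\,h((f-y)/r)$,
  \[ g_1=2\ip{df,n}\,dh_r,\qquad g_2=dh_r^2 . \]
  Both tensors are bounded and supported in a set of area $O(r^2)$, and
  $\|g_1\|_1=o(r^2)$. By (T1) and (T3),
  \[ \lim_{r\to0}r^{-2}\ip{e,D^2F(0)(Z_r,Z_r)}
     =2\int_{n^\perp}\ip{T(y)\nabla h,\nabla h}. \]
  Being trace free and non--zero, $T(y)$ has an eigenvector with negative
  eigenvalue. Take $d+1$ functions $h$ that are linearly independent on
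  $n^\perp$ and compress them strongly in that direction. The right hand side is
  then negative definite on their span. Now fix a small $r$.
\end{proof}

\begin{The}\label{th:penalty}
  There is a constant $\Lambda$, depending on $M$, such that all embeddings
  $f\in\X$ satisfy
  \[ \W(f)+\Lambda|\tau(f)-\tau_0|\ge w(\tau_0). \]
\end{The}
\begin{proof}
  It suffices to consider smooth embeddings. Suppose that for every $k$ the
  infimum $m_k$ of $\W+k|\tau-\tau_0|$ is less than $w(\tau_0)$. Choose $f_k$ for
  which this functional is less than both $m_k+1/k$ and $w(\tau_0)$. Then
  $\tau(f_k)\to\tau_0$, and we may assume the sequence to be normalized. Its limit
  is a weak embedding, to which we apply Lemma~\ref{lem:negative}.

  On a small closed ball in $\mathcal Z$ put $F_k(Z)=\tau(f_k+Z\circ f_k)$ and
  $\W_k(Z)=\W(f_k+Z\circ f_k)$. By \eqref{eq:basic} the $\W_k$ are bounded in
  $C^2$. The $F_k$ are bounded in $C^3$ and converge pointwise to $F$ by (T2). So
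  they converge in $C^2$. Let $Z_k$ minimize
  \[ \W_k(Z)+k|F_k(Z)-\tau_0|+|Z|^2 . \]
  Comparison with $Z=0$ gives $|Z_k|^2\le1/k$ and $\W_k(Z_k)<w(\tau_0)$. Hence
  $F_k(Z_k)\ne\tau_0$. Let $e_k$ be the unit vector in the direction of
  $F_k(Z_k)-\tau_0$. We may assume $e_k\to e$. On the kernel of $DF_k(Z_k)$, which
  has codimension at most $d$, minimality gives
  \[ \ip{e_k,D^2F_k(Z_k)}\ge-C/k . \]
  For large $k$ this contradicts Lemma~\ref{lem:negative}.
\end{proof}

Let $f\in\X$ be a weak embedding. By Lemma~\ref{lem:order} its sheets at any point
are graphs $h_1\le\dots\le h_N$ over a common tangent plane. The variations that
separate the sheets form the convex cone
\[ \K=\{V\in\X\mid\side(x',x)\ip{V(x')-V(x),\nu(x)}>0\text{ on }\mathcal P\}. \]
It is not empty: locally take $V=(0,0,i)$ on the $i$th sheet, and combine these
fields by a partition of unity on $\R^3$. Its closure $\bar\K$ is therefore defined
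by the weak inequality.

\begin{Cor}\label{cor:multiplier}
  Every weak embedding $f\in\X$ is a limit in $\X$ of smooth embeddings and
  satisfies $\W(f)\ge w(\tau_0)$. In the case of equality there is $e\in\R^d$ such
  that
  \[ \E(V):=d\W_f(V)+\ip{e,d\tau_f(V)}\ge0\qquad\text{for all }V\in\bar\K . \]
\end{Cor}
\begin{proof}
  Let $V\in\K$. Near a point of contact with horizontal tangent plane, the sheets
  of $f+tV$ are graphs of $h_i+t(c_i+o(1))$. Here $c_1<\dots<c_N$ are the vertical
  components of $V$ at that point, and $o(1)$ is small if $t$ and the
  neighborhood are small. By compactness, $f+tV$ is an embedding for small $t>0$.
  Theorem~\ref{th:penalty} gives $\W(f)\ge w(\tau_0)$. In the case of equality it
  also gives $d\W_f(V)+\Lambda|d\tau_f(V)|\ge0$. So the convex set
  $(d\W_f,d\tau_f)(\K)\subset\R\times\R^d$ misses the open convex cone
  $\{(a,b)\mid a+\Lambda|b|<0\}$. A separating linear functional is a positive
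  multiple of $a+\ip{e,b}$ for some $e$.
\end{proof}

\section{Optimal Realizations}\label{sec:main}

We now come to the main result.

\begin{Def}
  An \emph{optimal realization} of $M$ is a weak embedding $f\in\X$ with
  $\W(f)=w(\tau_0)$.
\end{Def}

\begin{The}\label{th:main}
  Every compact Riemann surface $M$ has an optimal realization. More precisely,
  every sequence of smooth conformal embeddings whose Willmore energies tend to
  the infimum has a normalized subsequence that converges uniformly to one.
  Every optimal realization $f$ has the following properties.
  \begin{enumerate}
  \item[i)] It is a conformal immersion of class $C^2\cap W^{3,2}$ and a
    $C^1$--limit of smooth embeddings.
  \item[ii)] There is a holomorphic quadratic differential $q$ on $M$ such that
    the sheets $h_1\le\dots\le h_N$ at any point, with their upward normals,
    satisfy
    \[ (\Delta H+2H(H^2-G))\,d\sigma=\delta^*(q)+P_i-P_{i+1}\qquad
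       \text{on the $i$th sheet} \]
    in the sense of distributions. Here $P_1=P_{N+1}=0$, and $P_j$ is a
    non--negative measure without atoms supported in $\{h_{j-1}=h_j\}$.
  \item[iii)] Near every point that does not belong to a contact pair, $f$ is
    smooth and solves \eqref{eq:cw}.
  \end{enumerate}
\end{The}

\begin{proof}
  \emph{Step 1: Existence.} Let $f_k$ be a normalized minimizing sequence with
  limit $f$. Applying Theorem~\ref{th:penalty} to the embeddings of
  Proposition~\ref{pro:surgery} gives, for good radii,
  \begin{equation}\label{eq:hole}
    \sum_{y\in Y}\mu_y(r/16)\le
    C\sum_{y\in Y}\big(\mu_y(16r)-\mu_y(r/16)\big)+C\sqrt r .
  \end{equation}
  Letting $r\to0$ with $Y=f(S)$ shows $\mu(S)=0$. So \eqref{eq:helein} applies to
  $f_k$ on a small disc around each point of $S$. The $u_k$ are bounded on its
  boundary and hence inside. Thus we may take $S=\emptyset$, and the convergence
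  is uniform.

  Now \eqref{eq:hole} holds for every single point $y$. It gives
  $\mu_y(r/16)\le\theta\mu_y(16r)+\sqrt r$ with $\theta=C/(C+1)<1$. Among the radii
  $256^{-n}r_0$, the number of those that are not good is bounded independently
  of $y$, because the number of clusters is bounded and the shells are disjoint.
  Iteration yields
  \begin{equation}\label{eq:morrey}
    \int_{f^{-1}(B_r(y))}|A|^2d\sigma\le\mu_y(r)\le Cr^\alpha
  \end{equation}
  for some $\alpha\in(0,1)$ and all $y$ and $r$. In a holomorphic coordinate
  \begin{equation}\label{eq:laplace}
    \Delta f=2He^{2u}\nu ,
  \end{equation}
  so the integral of $|\Delta f|$ over discs of radius $r$ is
  $O(r^{1+\alpha/2})$. Hence $f\in C^{1,\alpha/2}$. By lower semicontinuity and
  Corollary~\ref{cor:multiplier}, $f$ is an optimal realization.

  Conversely, let $f$ be any optimal realization. By
  Corollary~\ref{cor:multiplier} it is a limit in $\X$ of smooth embeddings. Their
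  conformal reparametrizations converge uniformly to $f$ without concentration of
  curvature. By \eqref{eq:helein} a subsequence is normalized with
  $S=\emptyset$. The argument above only used $\W(f_k)\to w(\tau_0)$ and
  $\tau(f_k)\to\tau_0$, so $f$ satisfies \eqref{eq:morrey} and is of class
  $C^{1,\alpha/2}$.

  \emph{Step 2: The pressure.} Consider the sheets $h_1\le\dots\le h_N$ over a
  small disc. For a test function $\zeta$ on the disc let $V_i$ be $(0,0,\zeta)$
  on the $i$th sheet and zero elsewhere. If $\zeta\ge0$, then
  $V_j+\dots+V_N\in\bar\K$. So $\zeta\mapsto\E(V_j+\dots+V_N)$ is a non--negative
  measure $m_j$. If $j=1$, or if $\supp\zeta$ misses $\{h_{j-1}=h_j\}$, then both
  signs of $\zeta$ are allowed. Hence $m_1=0$ and $m_j$ is supported in
  $\{h_{j-1}=h_j\}$. With $m_{N+1}=0$ we get
  \begin{equation}\label{eq:weak}
    \E(V_i)=\int\zeta\,d(m_i-m_{i+1}).
  \end{equation}
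  We shrink the disc so that the $m_j$ are finite, and regard $P_j=m_j/\nu_3$ as a
  measure on the intersection of the two sheets in $\R^3$.

  \emph{Step 3: $f\in W^{2,p}$ for all $p<\infty$.} Write $h=h_i$ and
  $m=m_i-m_{i+1}$. We have $g^{ab}h_{ab}=2H\sqrt{1+|Dh|^2}$, where the inverse
  metric $g^{ab}$ is H\"older continuous. So \eqref{eq:weak} has the form
  \[ \int Hg^{ab}\zeta_{ab}=\int\ip{B,D\zeta}+\int\zeta\,dm,\qquad
     |B|\le C(1+|D^2h|^2), \]
  for compactly supported $\zeta\in C^1\cap W^{2,2}$. Let $I$ be the convolution
  of $|B|$ with $1/|x|$. We claim that $I\in L^p_{loc}$ with $2<p<\infty$ implies
  $H\in L^p_{loc}$. Indeed, for smooth $\psi$ solve $g^{ab}\xi_{ab}=\psi$ with zero
  boundary values, so that $\|\xi\|_{W^{2,p'}}\le C\|\psi\|_{p'}$. Insert
  $\zeta=\chi\xi$ with a cut--off function $\chi$. Since $W^{2,p'}$ embeds into
  $W^{1,2}\cap C^0$ and $\int|B||D\zeta|\le C\int I\,|D^2\zeta|$, we obtain
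  $|\int\chi H\psi|\le C\|\psi\|_{p'}$. This proves the claim.

  By \eqref{eq:morrey}, the part of $I$ that comes from $|x|\sim2^{-n}$ is
  $O(2^{-n})$ in $L^1$ and $O(2^{n(1-\alpha)})$ in $L^\infty$. So $I\in L^p$ for
  $p<(2-\alpha)/(1-\alpha)$, and $h\in W^{2,p}$ for some $p>2$. Then
  $B\in L^{p/2}$, and $I\in L^{\tilde p}$ for all finite $\tilde p$ with
  $1/\tilde p>2/p-1/2$. Finitely many repetitions reach every exponent. By
  \eqref{eq:laplace}, $f\in W^{2,p}$ for all $p$.

  In a holomorphic coordinate, \eqref{eq:weak} now reads
  \begin{equation}\label{eq:poisson}
    \Delta(H\nu_3)=m_i-m_{i+1}+\operatorname{div}B',
  \end{equation}
  where $B'$ is a smooth expression in $z$, $df$ and $D^2f$ that lies in every
  $L^p$. If $c$ is H\"older continuous, then so is $(c(z)-c(z'))\log|z-z'|$,
  uniformly in $z'$. Therefore, on the $i$th sheet,
  \begin{equation}\label{eq:potential}
    H_i(z)=\frac1{2\pi}\int\log|z-z'|\,d(P_i-P_{i+1})(z')
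    +\text{H\"older continuous}.
  \end{equation}
  For $r\ge0$ and $y\in\R^3$ put
  \[ \Phi_j^r(y)=\frac1{2\pi}\int\log\frac1{r+|y-y'|}\,dP_j(y'),\qquad
     \Phi_j=\Phi_j^0 . \]
  Since $f$ is conformal and $C^1$, the quotient $|f(z)-f(z')|/|z-z'|$ is
  continuous and positive up to the diagonal. Hence
  \begin{equation}\label{eq:H}
    H_i=\Phi_{i+1}-\Phi_i+\text{continuous}.
  \end{equation}

  \emph{Step 4: The $\Phi_j$ are locally bounded.} Let $y\in\supp P_j$. Write the
  sheets $j-1$ and $j$ as graphs over their common tangent plane at $y$. Their
  difference $v$ is non--negative and $v(0)=0$. By Green's formula
  $\int\Delta v\,d\omega\ge0$, where $\omega$ is the probability measure
  $\frac2{\pi r^2}\log\frac r{|x|}\,dx$ on $|x|<r$. For each of the two graphs
  $\Delta h=2H+O(|Dh|^2|D^2h|)$ and $|Dh|^2\le C|x|$. So the error term has bounded
  $\omega$--mean. The $\omega$--mean of $\Phi_l$ over either graph is
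  $\Phi^r_l(y)+O(1)$. Thus \eqref{eq:H} gives, for small $r>0$,
  \begin{equation}\label{eq:convex}
    2\Phi^r_j\le\Phi^r_{j-1}+\Phi^r_{j+1}+C\qquad\text{on }\supp P_j ,
  \end{equation}
  with $C$ independent of $r$ and locally uniform in $y$.

  Let $\chi\ge0$ be a smooth cut--off function on $\R^3$ supported in our
  neighborhood. Define $\Psi_j^r$ like $\Phi_j^r$, with $\chi P_j$ in place of
  $P_j$. Then $|\Psi^r_j-\chi\Phi_j^r|\le C$ on $\supp\chi$, so the $\Psi^r_j$
  satisfy \eqref{eq:convex} on $\supp\chi P_j$. If $y^*$ is a point of this
  support nearest to $y$, then $|y^*-y'|\le2|y-y'|$ for all $y'$ in the support.
  Hence $\Psi^r_j(y)\le\Psi^r_j(y^*)+C$. The finite numbers
  $s_j=\sup_{\R^3}\Psi^r_j\ge-C$ therefore satisfy
  \[ 2s_j\le s_{j-1}+s_{j+1}+C,\qquad s_1=s_{N+1}=0 . \]
  This bounds them independently of $r$. Letting $r\to0$ proves the claim.

  In particular $H$ is bounded, and the $P_j$ have no atoms and locally finite
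  logarithmic energy. By \eqref{eq:poisson} we get $H\in W^{1,2}$, and by
  \eqref{eq:laplace} we get $f\in W^{3,2}$.

  \emph{Step 5: $f\in C^2$.} By \eqref{eq:laplace} and \eqref{eq:potential}, $f$
  differs by a $C^2$--map from the convolution of $|z|^2\log|z|$ with a finite
  vector valued measure without atoms. The derivative $\partial_z^2$ of this
  kernel is $\bar z/2z$, which is bounded and continuous for $z\neq0$. So
  $f_{zz}$ and $\mathring A$ are continuous. It remains to show that the $\Phi_j$
  are continuous.

  A bounded logarithmic potential of a positive measure is lower semicontinuous
  and is at each point the limit of its means. So every point is a Lebesgue point
  of $H$, and hence of the second derivatives of the graphs. The graphs therefore
  have second order Taylor expansions everywhere. At $y\in\supp P_j$ the form
  $A_j-A_{j-1}$ is positive semidefinite. It is degenerate, because $y$ is not
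  isolated in $\supp P_j$. Hence
  $H_j-H_{j-1}=|\mathring A_j-\mathring A_{j-1}|/\sqrt2$ at $y$. By \eqref{eq:H},
  the restriction of $2\Phi_j-\Phi_{j-1}-\Phi_{j+1}$ to $\supp P_j$ is continuous.

  Fix $y$ and put $a_j=\limsup_{y'\to y}\Phi_j(y')-\Phi_j(y)\ge0$. If
  $y\notin\supp P_j$, then $a_j=0$. Otherwise let $y_n\to y$ and let $y_n^*$ be
  nearest points in $\supp P_j$. The functions $\log(|y_n^*-y'|/|y_n-y'|)$ are at
  most $\log2$ on the support and tend to zero for $y'\ne y$. By Fatou's lemma
  $\limsup(\Phi_j(y_n)-\Phi_j(y_n^*))\le0$. So $a_j$ is realized along the
  support. In both cases $2a_j\le a_{j-1}+a_{j+1}$. Since $a_1=a_{N+1}=0$, all
  $a_j$ vanish. Together with Corollary~\ref{cor:multiplier} this proves i).

  \emph{Step 6: The equation.} We now know $\nu\in\X$. If $V$ is tangential, then
  $\pm V\in\bar\K$ and $\E(V)=0$. So \eqref{eq:weak} gives
  $\E(\zeta\nu)=\int\zeta\,d(P_i-P_{i+1})$ for test functions on the $i$th sheet.
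  The usual formula for $d\W_f(\zeta\nu)$ holds by approximation. By (T1) and
  $\dot g=-2\zeta A$ we have $\ip{e,d\tau_f(\zeta\nu)}=-\int\zeta\,\delta^*(q)$ for
  a holomorphic $q$ that depends only on $e$. This proves ii). Where there is no
  contact, \eqref{eq:potential} and \eqref{eq:laplace} give $f\in C^{2,\gamma}$
  for some $\gamma>0$. By Schauder estimates for \eqref{eq:poisson} and
  \eqref{eq:laplace}, $f\in C^{n,\gamma}$ then implies $H\in C^{n-1,\gamma}$ and
  $f\in C^{n+1,\gamma}$. This proves iii).
\end{proof}

If $w(\tau_0)<8\pi$, there is no contact by the Li--Yau inequality \cite{LY}, and
we recover the theorem of Kuwert and Sch\"atzle in $\R^3$.

\section{Tori with Self--Contact}\label{sec:contact}

In this section we show that contact does occur. The reason is that a long neck
can be twisted at almost no cost if its sheets may cross, but not if they have
to stay disjoint.

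We describe Teichm\"uller space by the tori $\C/(2\pi i\Z+2\pi(b+ia)\Z)$ with
$a\in\R$ and $b>0$. We write $w(a,b)$ for the infimum and $z=s+iy$ for the
coordinate. Tori of revolution show that $w(0,b)<8\pi$, see \cite{HP,DMSS}.

\begin{The}\label{th:contact}
  There are tori with arbitrarily large $b$ for which no smooth conformal
  embedding attains $w(a,b)$. Every optimal realization of such a torus touches
  itself.
\end{The}

Let $f_k$ be conformal embeddings of tori with $b_k\to\infty$ and
$\W(f_k)\le9\pi$. Let $\bar u_k(s)$ be the mean of $u_k$ over the circle at $s$.
The functions $\Delta u_k=-G_ke^{2u_k}$ are bounded in $L^1$, and the gradients of
the Green functions are bounded by $C(1+1/\mathrm{dist})$. So $\nabla u_k$ is
bounded in $L^{3/2}$ on cylinders of unit length. For any sequence $s_k$, the proof
of the Compactness Theorem then applies to translates of
$e^{-\bar u_k(s_k)}f_k(s_k+\cdot)$. Off a finite set they subconverge to a
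conformal immersion $g$ of $\R\times S^1$, the \emph{bubble} at $s_k$. Inversion
in a ball that is missed by all these surfaces turns $g$ into a branched conformal
immersion $\hat g$ of the sphere. As in Lemma~\ref{lem:branch}, $\hat g$ is
unbranched. We need two special cases.
\begin{enumerate}
\item[a)] If $\int|A_k|^2d\sigma_k\to0$ on all cylinders of bounded length around
  $s_k$, then $\hat g$ is a round sphere and $g$ is a plane with one end of the
  cylinder at infinity. So $g=(e^{\pm z},0)$ up to a similarity. By
  Lemma~\ref{lem:flat} the convergence is locally strong in $W^{2,2}$, with
  uniform convergence of the conformal factors.
\item[b)] If $s_k$ minimizes $\bar u_k$, then both ends of $g$ lie at infinity,
  since $\bar u\to-\infty$ at any other end. So $\hat g$ has a double point. By
  \cite{LY,KL}, $\W(\hat g)\ge\W(g)+8\pi$, and thus
  $\int|\mathring A|^2d\sigma=2\W(\hat g)-8\pi\ge8\pi$. In the case of equality $g$
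  is a complete minimal annulus of total curvature $-4\pi$, that is, a catenoid.
\end{enumerate}

\begin{Lem}\label{lem:twist}
  If $\limsup\W(f_k)\le8\pi$, then $a_k\to0$ modulo $\Z$. In particular
  $\liminf_{b\to\infty}w(\frac12,b)>8\pi$.
\end{Lem}
\begin{proof}
  Take a bubble as in b) and invert the sequence, so that this bubble becomes
  $\hat g$. The new $\bar u_k$ has its minimum at unbounded distance from $s_k$.
  This gives a second bubble as in b). Since
  $\int|\mathring A_k|^2d\sigma_k=2\W(f_k)\le16\pi+o(1)$, the first bubble is an
  inverted catenoid and the second is a catenoid. We put the center of the latter
  at the origin. The two bubbles contribute $24\pi$ and $8\pi$ to
  $\int|A_k|^2d\sigma_k\le32\pi+o(1)$.

  Remove from the torus the cylinders of length $2R$ around the two bubbles. Two
  necks remain. We call a quantity \emph{small} if it tends to zero as first
  $k\to\infty$ and then $R\to\infty$. The integral of $|A|^2$ over the necks is
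  small. By a), each piece of a neck of fixed length is close to a similar copy
  of $e^{\pm z}$. Along a neck the sign is constant, so the radii grow
  geometrically away from the catenoid. Summing the displacements of the centers,
  we see that each piece is close to a planar annulus centered at the origin.

  Let $t(p)=\log|p|$ for $p\in\R^3$, and consider the integers $j$ for which both
  necks cross the shell $|t-j|\le5$. Let $\kappa_j^2$ be the integral of $|A|^2$
  over the parts of the necks in this shell. By the inequalities of Poincar\'e and
  Morrey, in $|t-j|\le3$ each neck lies within $C\kappa_je^j$ of a plane whose
  normal is $C\kappa_j$--close to $\nu$ in $L^2(ds\,dy)$. Let $d_je^j$ be the
  larger of the distances of these two planes from the origin. Comparing
  consecutive planes gives $d_{j+1}\le e^{-1}d_j+C(\kappa_j+\kappa_{j+1})$, and the
  first $d_j$ is small. So $\sum\lambda_j^2$ is small, where
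  $\lambda_j=\kappa_j+\kappa_{j+1}+d_j$. The angle between the two planes is at
  most $C\lambda_j$, since otherwise one neck would pass from one side of the
  other to the opposite side and meet it.

  Hence there is a curve $n(t)$ of unit vectors such that, for $j\le t\le j+1$ and
  on both necks,
  \[ |n'|+|\ip{f,n}|/|f|+\|\nu\mp n\|_{L^2(ds\,dy)}\le C\lambda_j , \]
  with a fixed sign on each neck. Complete $n$ to an orthonormal frame
  $E_1,E_2,n$ with $E_1'$ and $E_2'$ parallel to $n$, and put
  $\vartheta(p)=\arg(\ip{p,E_1(t)}+i\ip{p,E_2(t)})$. Along the necks, the gradients
  of $t$ and $\vartheta$ in the metric $|dp|^2/|p|^2$ are orthonormal up to
  $O(\lambda_j^2)$. Their components normal to the surface are
  $O(\lambda_j+|\nu\mp n|)$. So $(t,\vartheta)\circ f$ is conformal up to a
  quadratic error:
  \[ |\vartheta_s\pm t_y|\le C(\lambda_j^2+|\nu\mp n|^2). \]
  Since $\oint t_y\,dy=0$, the integral of $\vartheta_s$ over each neck is small.

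  Orient the frame so that $\vartheta-y$ has degree zero on the circles. We have
  shown that the circular mean of $\vartheta-y$ is almost the same at the two ends
  of each neck. On a catenoid a curve $y=\mathrm{const}$ has the same asymptotic
  direction at both ends. On an inverted catenoid its two ends therefore leave the
  double point in the same direction. So modulo $2\pi$ the mean of $\vartheta-y$
  is also almost the same on both sides of each bubble. But under the period
  $2\pi(b_k+ia_k)$ it changes by $-2\pi a_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:contact}]
  The second statement follows from the first by Theorem~\ref{th:main}. Suppose
  that $w(a,b)$ is attained by a smooth embedding whenever $b$ is large. By
  Lemma~\ref{lem:twist} there is $\eps\in(0,1)$ with $w(\frac12,k)>8\pi+\eps$ for
  all large $k$. Put
  \[ N_k(a,b)=\big(\eps^2(a-\tfrac12)^2+(16\pi^2)^2(b-k)^2\big)^{1/2}. \]
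  By Theorem~\ref{th:penalty}, $w$ is lower semicontinuous. At $(0,k)$ the function
  $w+N_k$ is less than $8\pi+\eps$. So it attains its minimum at a point
  $(a_k,b_k)\neq(\frac12,k)$ with $b_k\to\infty$. Let $f_k$ be a smooth embedding
  that attains $w(a_k,b_k)$. All small perturbations of $f_k$ are embeddings.
  With $\tau=(a,b)$ and $e_k=\nabla N_k(a_k,b_k)$ it follows that
  \begin{equation}\label{eq:stable}
    D^2\W+\ip{e_k,D^2\tau}\ge0
  \end{equation}
  on the kernel of $d\tau$ at $f_k$, which has codimension at most $2$. We may
  assume $e_k\to e$.

  Since $b_k\to\infty$, there is a bubble as in a), say $g=(e^z,0)$. Consider the
  variations $(0,0,e^s\psi)$ of the rescaled surfaces, with
  $\psi\in C_0^\infty(\R\times S^1)$. On a torus, Fourier series give
  $|D^2\tau(0)(\beta,\beta)|\le C\|\beta\|_2^2$ with an absolute constant, and a
  variation $\dot g$ of the flat metric changes $b$ and $a$ by
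  $\frac1{8\pi^2}\int(\dot g_{ss}-\dot g_{yy})$ and
  $\frac1{4\pi^2}\int\dot g_{sy}$. So on these variations the forms
  \eqref{eq:stable} converge to twice
  \[ \int\tfrac14(\Delta\psi+2\psi_s+\psi)^2
     +c_1\big((\psi_s+\psi)^2-\psi_y^2\big)+2c_2(\psi_s+\psi)\psi_y\;ds\,dy , \]
  where $(c_2,c_1)=e/8\pi^2$. The symbol of this form on $e^{i(\omega s+ly)}$ is
  \[ \tfrac14(1-l^2-\omega^2)^2+\omega^2+c_1(1+\omega^2-l^2)+2c_2\,\omega l . \]
  If $c_2\ne0$, it is negative for $l=1$ and a suitable small $\omega$. If
  $c_2=0$, then $c_1=2$ or $c_1=-2$, and it is negative for $\omega=0$ and $l=2$ or
  $l=0$, respectively. In every case the form is negative definite on a
  3--dimensional space of functions $\psi$. For large $k$ this contradicts
  \eqref{eq:stable}.
\end{proof}

The argument does not identify the tori in question, and it does not describe
their contact sets.

\appendix
\section*{Appendix. Filling disjoint annuli by disjoint discs}

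Biharmonic extension does not preserve the order of boundary data. In this
appendix we correct it at a cost proportional to the curvature energy. We write
$p'$ for the horizontal part of $p\in\R^3$.

\begin{Lem}\label{lem:extension}
  For each $N$ there are $\eps_0,C>0$ with the following property. Let
  $f_1,\dots,f_N$ be smooth conformal embeddings of $\frac14<|z|<4$ with disjoint
  images, such that $|u_i|\le\eps$ and $\|f_i-(z,0)\|_{W^{2,2}}\le\eps$ for some
  $\eps\le\eps_0$. Put $E=\sum_i\int|A_i|^2d\sigma_i$. Then there is $R\in[1,2]$
  such that each annulus meets the cylinder $|p'|=R$ transversally in a single
  closed curve. Moreover, there are disjoint smooth graphs $h_i$ over the closed
  disc of radius $R$ that agree with the annuli to first order along these
  curves and satisfy
  \[ \|h_i\|_{C^1}\le C\eps,\qquad\int|D^2h_i|^2\le CE . \]
\end{Lem}
\begin{proof}
  \emph{The radius.} Push the measures $\sum|A_i|^2d\sigma_i$ and
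  $\sum|D^2f_i|^2dx\,dy$ forward to the real line by the $2$--Lipschitz functions
  $|f_i'|$. By the Hardy--Littlewood inequality there is $R\in[1,2]$ such that, for
  all $t>0$, their masses on $[R-t,R+t]$ are at most $CEt$ and $C\eps^2t$. Let
  $|f_i'(z)|=R$ and $t\le\frac12$. Summing the Poincar\'e inequality over dyadic
  discs around $z$ shows the following for the disc $B_t(z)$. The $L^4$--mean of
  $df_i-d(z,0)$ is $O(\eps)$, and that of $\nu_i-\nu_i(z)$ is $O(\sqrt{Et})$. By
  Morrey's inequality,
  \begin{itemize}
  \item[$(*)$] on $B_t(z)$ the map $f_i$ is within $C\eps t$ of a translate of
    $(z,0)$, and its image is within $C\sqrt E\,t^{3/2}$ of the tangent plane at
    $z$.
  \end{itemize}
  In particular the intersection with the cylinder is transversal and projects
  bijectively onto the circle. Let $a_i$ be the height and $\xi_i\in\R^2$ the slope
  of the $i$th annulus, as functions on the circle. They are $O(\eps)$, and the
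  coarea formula bounds the squared $L^2$--norm of the derivative of $\xi_i$ by
  $CE$. We number the annuli so that $a_1<\dots<a_N$. If $E=0$, flat discs have
  the required properties. So let $E>0$.

  \emph{Disjointness.} Put $v=a_{i+1}-a_i>0$ and $\xi=\xi_{i+1}-\xi_i$. We claim
  that at each point of the circle
  \begin{equation}\tag{A.1}\label{eq:slope}
    |\xi|\,t\le4v+C\sqrt E\,t^{3/2}\qquad\text{for }t\le\tfrac12 .
  \end{equation}
  Otherwise take the segment of length $t$ in the direction $\xi$, centered at the
  corresponding point of the upper annulus. By $(*)$ its image stays in the
  vertical cylinder of radius $3t/4$ around the given point. It begins below and
  ends above the piece $f_i(B_t(z))$ of the lower annulus. This piece projects with
  degree one onto the base of that cylinder. So the two annuli would meet.

  \emph{The extension.} Let $b_i$ be the biharmonic function on the disc with
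  boundary value $a_i$ and boundary gradient $\xi_i$. By Fourier series, $b_i$
  differs from an affine function by $O(\sqrt E)$ in the Sobolev space
  $H^{5/2}\subset W^{2,2}\cap C^{1,1/2}$. Put $V=b_{i+1}-b_i$ and
  \[ t=R-|x|,\qquad s=K\sqrt E\,(R^2-|x|^2)^{3/2},\qquad\tilde V=s\,\gamma(V/s). \]
  Here $K$ is a large constant, and $\gamma\ge0$ is a smooth function with
  $\gamma(\lambda)=0$ for $\lambda\le1$ and $\gamma(\lambda)=\lambda$ for
  $\lambda\ge2$. Then $\tilde V\ge0$ is smooth, equals $V$ near the boundary and is
  $O(\eps)$ in $C^1$. Outside the set $\Omega=\{s\le V\le2s\}$ we have
  $|D^2\tilde V|\le|D^2V|$. On $\Omega$,
  \[ |D^2\tilde V|\le C\big(|D^2V|+|D^2s|+(|DV|^2+|Ds|^2)/s\big). \]
  So $\int|D^2\tilde V|^2\le CE$ will follow from
  \begin{equation}\tag{A.2}\label{eq:omega}
    |DV|\le C\sqrt{Et}\ \text{ on }\Omega,\qquad\int_\Omega\frac{dx}t\le C .
  \end{equation}

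  For $t\le\frac1{16}$ evaluate $v$ and $\xi$ at the nearest boundary point.
  Applying \eqref{eq:slope} with $8t$ gives $|V-v|\le\frac12v+\frac12s$ if $K$ is
  large. On $\Omega$ this implies $v/5\le s\le3v$. So on each ray $t$ is confined
  to an interval whose end points have bounded ratio. By \eqref{eq:slope} again,
  $|\xi|$ and hence $|DV|$ are $O(\sqrt{Et})$ there. For $t\ge\frac1{16}$ we use
  that $V=\ell+O(\sqrt E)$ in $C^1$ with $\ell$ affine. Since $v>0$, we have
  $\ell\ge-C\sqrt E$ on the whole disc. Hence $|D\ell|\le16(\ell(x)+C\sqrt E)$,
  which is $O(\sqrt E)$ for $x\in\Omega$. This proves \eqref{eq:omega}.

  Finally put $h_1=b_1$ and $h_{i+1}=h_i+\tilde V+\sqrt E\,(R^2-|x|^2)^2$.
\end{proof}

\end{document}
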